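\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\nn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\ee}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\newcommand{\MX}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

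\title[Modular L-values modulo $p$]{On the non-triviality of modular L-values modulo $p$\\ over the cyclotomic $\Z_\ell$-extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a newform of weight two and $\ell$ an odd prime. We consider the central L-values of the twists of $f$ by the characters of the cyclotomic $\Z_\ell$-extension of $\Q$. We prove that their $p$-adic valuations are eventually bounded for every prime $p\neq\ell$, and eventually zero for $p$ in a set of density one. This analogue of Washington's theorem was open for $\ell\geq5$. For a non-CM elliptic curve, it follows that the $p$-primary Tate--Shafarevich group stabilises in the tower for $p$ in a set of density one. The proof takes as input the effective equidistribution theorem announced by Lindenstrauss, Mohammadi and Yang.
\end{abstract}
\maketitle
\tableofcontents

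\section{Introduction}

Fix distinct primes $\ell$ and $p$. When a motive is twisted along a $\Z_\ell$-extension, its normalised L-values and the associated cycles ought to be non-zero modulo $p$ with finitely many exceptions, unless a sign or a congruence intervenes. The prototype is Washington's theorem on Dirichlet L-values, which bounds the $p$-part of the class number in the cyclotomic $\Z_\ell$-extension of an abelian field (\cite{Wa}, \cite{Si}). Over anticyclotomic towers there is an extensive theory, due to Vatsal \cite{Va}, Cornut \cite{Co} and Hida \cite{Hi}, and extended to generalised Heegner cycles by Burungale \cite{Bu}. In all these works the invariant is a character sum of the values of one fixed function at special points.

For a cusp form over the cyclotomic tower, those values are replaced by the modular symbols $\{\infty,a/\ell^n\}$. Modulo $p$, such a symbol depends on the entire continued fraction of $a/\ell^n$. Moreover, a character of the $\Z_\ell$-extension only sees sums of $(\ell-1)/2$ symbols, permuted by the roots of unity in $\Z_\ell$. For $\ell\geq5$, systematic cancellation in these sums modulo $p$ had not been excluded. We exclude it modulo every sufficiently large integer.

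We regard $\overline\Q$ as a subfield of $\C$. For each prime $p$ we fix an embedding $\iota_p:\overline\Q\to\C_p$ and let $v_p$ be the resulting valuation, with $v_p(p)=1$. Let $\ell$ be an odd prime. For $n\geq2$, let $\fX_n$ be the set of Dirichlet characters of conductor $\ell^n$ and $\ell$-power order, and $\Q_n$ the field they cut out. Put $\fX=\bigcup\fX_n$ and $\Q_\infty=\bigcup\Q_n$.

Let $f\in S_2(\Gamma_1(N))$ be a normalised newform, with Hecke field $E_f$. There is a period $\Omega\in\C^\times$ such that
\[
\phi(x)=\frac{2\pi i}{\Omega}\Big(\int_{i\infty}^{x}f(z)\,dz+\int_{i\infty}^{-x}f(z)\,dz\Big)
\]
is an integer of $E_f$ for all $x\in\Q$. For $\chi\in\fX_n$, Birch's formula (cf.\ \cite{MTT}) reads
\begin{equation}\label{birch}
\cL(\chi):=\frac{\tau(\chi)L(f,\chi^{-1},1)}{\Omega}=\sum_{a\in(\Z/\ell^n)^\times/\pm1}\chi(a)\phi(a/\ell^n).
\end{equation}
Our main result places no condition on $N$, on $\ell$ or on the residual representations.

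\begin{thmA}
Let $f$ be a newform of weight two and $\ell$ an odd prime.
\begin{enumerate}
\item For every prime $p\neq\ell$ there is a constant $C_p$ such that $v_p(\cL(\chi))\leq C_p$ for all but finitely many $\chi\in\fX$.
\item For $p$ in a set of primes of density one, independent of the embeddings $\iota_p$, we have
\[v_p(\cL(\chi))=0\quad\text{for all but finitely many }\chi\in\fX.\]
\item There is an integer $n_0$ with the following property. For all but finitely many $p$ and all $n\geq n_0$, the proportion of $\chi\in\fX_n$ with $v_p(\cL(\chi))=0$ is at least a positive constant independent of $n$.
\end{enumerate}
\end{thmA}

Kato's Euler system turns this into a statement about Selmer groups.

\begin{corB}
Let $E/\Q$ be an elliptic curve without complex multiplication and $\ell$ an odd prime. The following holds for $p$ in a set of primes of density one.
\begin{enumerate}
\item The $p$-primary Selmer and Tate--Shafarevich groups of $E$ over $\Q_n$ are independent of $n$ for large $n$.
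\item If $F/\Q$ is a Galois extension of $p$-power degree unramified at $p$, then $E(F\Q_\infty)$ is finitely generated.
\end{enumerate}
\end{corB}

Part (2) is Mazur's finite generation conjecture \cite{Ma} for these fields $F$, which need not be abelian. For abelian $F$ it is due to Kato \cite{Ka} and Rohrlich \cite{Ro}.

Theorem A rests on a result about the homology $H=H_1(X_1(M),\Z)$ of a modular curve. Let $s\geq\max(1,\ord_\ell M)$ and let $U=u_0+\ell^s\Z_\ell$ with $u_0\in\Z_\ell^\times$. Given $\alpha_1,\dots,\alpha_h\in\Z_\ell^\times$ and $n\geq s$, let $H_n\subset H^h$ be the subgroup generated by
\[
\mathbf c_n(u)=\big(\{\alpha_ju_0/\ell^n,\ \alpha_ju/\ell^n\}\big)_{1\leq j\leq h},\qquad u\in U.
\]
Numerators are read modulo $\ell^n$. The paths are closed by Lemma \ref{reflect}.

\begin{thmC}
Suppose that the $\alpha_j$ are algebraic over $\Q$ and that $\alpha_j/\alpha_{j'}\notin\Q$ for $j\neq j'$. Then the index $[H^h:H_n]$ is finite and bounded for all large $n$.
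\end{thmC}

We should be explicit about the input and the scope. Theorem C, and hence Theorem A and Corollary B, use the main theorem of Lindenstrauss--Mohammadi--Yang \cite{LMY}, restated below as Theorem \ref{LMY}. That article outlines its proof and defers the full details. We quote the theorem and do not reprove it. Our other inputs are well established. One expects the conclusion of Theorem A(2), with an optimal period, at every non-Eisenstein prime $p\neq\ell$. We do not prove this, and we obtain nothing in higher weight or for $p=\ell$.

We turn to the strategy. Put $q=\ell^n$. If the index in Theorem C is large, then there are real harmonic forms $\omega_j$, of a fixed small size $t$, such that
\[
\Theta(u)=\sum_j\int_{\alpha_ju/q}^{i\infty}\omega_j
\]
is constant modulo $\Z$. Apart from its two ends in the cusps, each geodesic has length about $2\log q$. There are fewer than $q$ values of $u$, so these geodesics are far from independent. We cut a segment of length $O(\eps\log q)$ from the middle of each, and write $\Theta=\Theta_{\rm mid}+\Theta_{\rm out}$ accordingly. If $\Theta$ were constant, the means of $e^{2\pi i\Theta_{\rm mid}}$ and $e^{2\pi i\Theta_{\rm out}}$ would have the same modulus.

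The middle segments are short enough to equidistribute jointly, and the first mean is at least $q^{-O(\eps t^2)}$. Each of the $2h$ outer pieces is almost invariant under a unipotent M\"obius transformation of $u$. Because of the cut, these transformations can be taken congruent to $1$ modulo about $q^\eps$, so that modulo $q$ they generate a nilpotent group of bounded class. Repeated differencing in this group bounds the second mean by $q^{-c't^2}+q^{-\delta(\eps)}$, with $c'$ independent of $\eps$. The exponent $\delta(\eps)$ is tiny, but it does not depend on $t$. Choosing first $\eps$ and then $t$ gives a contradiction.

The closest earlier work is that of He and Yan \cite{HY}. They determine the eventual value of $v_p(\cL(\chi))$ under a conjecture on the joint distribution of cusps in non-congruence covers. They prove the required surjectivity for one coordinate, which settles $\ell=2$ and $\ell=3$. The link with generation of homology is due to Sun and Kim--Sun (\cite{KS}, see also \cite[\S1.4]{HY}). Modular symbols are known to equidistribute modulo $p$ on average over the denominator (\cite{LS}, \cite{CN}). For $p=\ell$ large, Geng and Zhai \cite{GZ} prove the vanishing of the $\mu$-invariant by finding a non-zero sum of symbols smaller than $p$. In our situation $p$ is fixed while the sums grow.

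Several ideas in the proof are borrowed. The use of unipotent dynamics to separate the translates by roots of unity goes back to \cite{Va} and \cite{Co}. For pairs of discrete horocycles see \cite{BM} and \cite{As}. The differencing is a form of Bergelson's PET induction, in the nilpotent setting of Leibman (\cite{Be}, \cite{Le}), and the cut resembles the truncation of digits in \cite{MR}. The Laplacian twisted by a small character is used as in \cite{PS} and \cite{PR}. That limited independence can control a sum modulo a large integer is familiar from \cite{BHLV}. The passage from symbols to L-values follows \cite{Wa}, and the density argument follows Horie \cite{Ho}.

In \S2 we collect facts about modular symbols and the twisted Laplacian. In \S3 we prove the orthogonality estimate which controls the outer pieces. Theorem C is proved in \S4.1, Theorem A in \S4.2 and Corollary B in \S5. The appendix describes the periodic orbits which occur in Theorem \ref{LMY}.

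\medskip
\noindent{\bf Notation.} We write $q=\ell^n$ and $\ee(x)=e^{2\pi ix}$, and $\E$ denotes an average. An element of $\Q_\ell$ occurring in the argument of a $1$-periodic function is read in $\Q_\ell/\Z_\ell\subset\R/\Z$. Put
\[
\nn(x)=\MX1x01,\qquad\bar\nn(x)=\MX10x1,\qquad\ba(y)=\MX{y^{1/2}}00{y^{-1/2}}.
\]
Elements of $\SL_2(\Z_\ell)$ with lower left entry divisible by $\ell$ act on $\Z_\ell$ and on $\Z/q$ by M\"obius transformations. Implied constants never depend on $n$ or on the forms $\omega$.

\section{Modular curves and modular symbols}

This section contains two elementary lemmas about integrals of harmonic forms along geodesics.

\subsection{Setup}
Let $M=M_0\ell^s\geq4$ with $s\geq1$ and $\ell\nmid M_0$. Put $\Gamma=\Gamma_1(M)$, $G=\SL_2(\R)$ and $X=\Gamma\backslash G$. We give $X$ its invariant probability measure. For a smooth function $\Phi$ on $G$, let $\|\Phi\|_B$ be the largest supremum of its derivatives of order at most $B$ along a fixed basis of left invariant vector fields. Right translation by $g$ is denoted by $\pi(g)$.

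Let $\cH\simeq H^1(X_1(M),\R)$ be the space of forms $\mathrm{Re}(F(z)dz)$ with $F\in S_2(\Gamma)$. Let $\|\omega\|$ be the supremum of the hyperbolic length of $\omega\in\cH$. Then $\|\omega\|\ll\|\omega\|_{L^2}\leq\|\omega\|$. Put
\[
\sigma_\omega(z)=\ee\Big(\int_z^{i\infty}\omega\Big),
\]
and regard $\sigma_\omega$ also as a function on $G$ through $g\mapsto g\cdot i$. It transforms under $\Gamma$ by a unitary character $\psi$ with $\psi(\nn(1))=1$, so it is a unit vector in $L^2(\Gamma\backslash G,\psi)$. Cusp forms have bounded derivatives on $G$, so $\|\sigma_\omega\|_B\ll_B1$ when $\|\omega\|\leq1$. Since $\omega$ is closed,
\begin{equation}\label{lip}
|\sigma_\omega(x+iy)-\sigma_\omega(x'+iy)|\leq2\pi\|\omega\|\,|x-x'|/y.
\end{equation}

\subsection{The lower end of a geodesic}

\begin{lm}\label{reflect}
Let $n\geq s$ and let $V\subset\Z_\ell^\times$ be a coset of $\ell^s\Z_\ell$. The cusps $a/q$ with $a\in V$ are $\Gamma$-equivalent. For $\omega\in\cH$ there is a $1$-periodic closed form $\omega'$ on the upper half plane, rapidly decreasing at $i\infty$, such that $\|\omega'\|=\|\omega\|$ and
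\[
\int_{a/q}^{a/q+i/(M_0q^2Y)}\omega=-\int_{a'/q+iY}^{i\infty}\omega',\qquad a'=-\frac1{M_0a},
\]
for all $a\in V$ and $Y>0$.
\end{lm}

\begin{proof}
Represent $a$ by an integer. Choose $a^*\equiv0\bmod M_0$ with $aa^*\equiv1\bmod q$, and let $\gamma=\MX a*q{a^*}\in\SL_2(\Z)$. Modulo $M$, the bottom row of $\gamma$ does not depend on $a\in V$. Hence neither does the coset $\Gamma\gamma$, nor the cusp $\Gamma\gamma\infty$, nor the form $\gamma^*\omega$. Since $M\mid qM_0$, we have $\gamma\nn(M_0)\gamma^{-1}\in\Gamma$. So the pullback $\omega'$ of $\gamma^*\omega$ under $z\mapsto M_0z$ is $1$-periodic. The formula follows from $\gamma(-a^*/q+iy)=a/q+i/(q^2y)$.
\end{proof}

\subsection{The twisted Laplacian}
The matrix coefficient $\langle\pi(g)\sigma_\omega,\sigma_\omega\rangle$ depends only on the hyperbolic distance $T$ from $i$ to $g\cdot i$. We denote it by $C_\omega(T)$.

\begin{lm}\label{spec}
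There are $t_1,c_1>0$, depending only on $\Gamma$, such that for $t=\|\omega\|\leq t_1$ and $T\geq0$,
\[
|C_\omega(T)|\ll e^{-c_1t^2T},\qquad C_\omega(T)\geq\tfrac12e^{-16\pi^2t^2T}-O(e^{-T/4}).
\]
\end{lm}

\begin{proof}
We may assume $t>0$. Let $\mu$ be the spectral measure of $\sigma=\sigma_\omega$ for the Laplacian twisted by $\psi$. Then $C_\omega(T)=\int\varphi_\xi(T)\,d\mu(\xi)$, where
\[
\varphi_\xi(T)=\frac1{2\pi}\int_0^{2\pi}(\cosh T+\sinh T\cos\theta)^{-\beta}d\theta,\qquad\xi=\beta(1-\beta),
\]
and $\beta\in[0,\frac12]\cup(\frac12+i\R)$. The bracket lies between $e^T\cos^2(\theta/2)$ and $e^T$. For real $\beta$ the integral is convex and invariant under $\beta\mapsto1-\beta$. Hence
\begin{equation}\label{sph}
\varphi_\xi(T)\geq e^{-2\xi T}\quad(\xi\leq\tfrac14),\qquad
|\varphi_\xi(T)|\ll e^{-\beta_0T}\quad(0\leq\beta_0\leq\min(\xi,\tfrac14)).
\end{equation}
We have $\int\xi\,d\mu=\|d\sigma\|_{L^2}^2\leq4\pi^2t^2$. So $\mu([0,8\pi^2t^2])\geq\frac12$, which gives the lower bound.

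For the upper bound it suffices to show that the twisted spectrum lies in $[\pi^2\|\omega\|_{L^2}^2,\infty)$. Let $\lambda_1>0$ be the spectral gap of the untwisted Laplacian, and suppose $4\pi t\leq\lambda_1^{1/2}$. Let $F$ be smooth and compactly supported on the open modular curve, and write $F=F_0+F_1$ with $F_0$ constant and $F_1$ of mean zero. Then $|d(F\sigma)|=|dF-2\pi iF\omega|$. As $\omega$ is coclosed, it is orthogonal to $dF$. Also $\|2\pi F_1\omega\|_{L^2}\leq\frac12\|dF\|_{L^2}$. Therefore
\[
\|d(F\sigma)\|_{L^2}\geq\tfrac12\big(\|dF\|_{L^2}^2+4\pi^2|F_0|^2\|\omega\|_{L^2}^2\big)^{1/2}\geq\pi\|\omega\|_{L^2}\|F\|_{L^2}.\qedhere
\]
\end{proof}

\section{Independence of Hecke points}

In \S3.1 we put the theorem of \cite{LMY} in classical terms. In \S3.2 we describe a differencing scheme, and in \S3.3 we combine the two. Throughout, $\nu_0$ denotes twice the order of $(\Z/M_0)^\times$.

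\subsection{Equidistribution}
Let $\Gamma^\sharp$ be the group of elements of $\SL_2(\Z[1/\ell])$ congruent to $\MX1*01$ modulo $M_0$. Put $G^\sharp=G\times\SL_2(\Q_\ell)$ and $X^\sharp=\Gamma^\sharp\backslash G^\sharp$. By strong approximation $X=X^\sharp/K_s$, where $K_s\subset\SL_2(\Z_\ell)$ is defined by the same congruence modulo $\ell^s$. Fix $P\geq1$ and embed $\SL_2(\Q_\ell)$ diagonally in $(G^\sharp)^P$. Put $D_T=\mathrm{diag}(\ell^{-T},\ell^T)$.

The following is the main theorem of \cite{LMY} for the group $\SL_2^P$ over $\Q$, the places $\{\infty,\ell\}$ and the local field $\Q_\ell$, written for right actions.

\begin{thm}[Lindenstrauss--Mohammadi--Yang]\label{LMY}
There are $A_1,\kappa_1>0$ and a Sobolev norm $\mathcal S$ on $(X^\sharp)^P$ with the following property. Let $x_0\in(X^\sharp)^P$, let $R$ be large in terms of the injectivity radius at $x_0$, and let $T\geq A_1R$ be an integer. Then one of the following holds.
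\begin{enumerate}
\item For all smooth compactly supported $\varphi$,
\[
\Big|\int_{\Z_\ell}\varphi(x_0\nn(b)D_T^{-1})\,db-\int_{(X^\sharp)^P}\varphi\Big|\leq\mathcal S(\varphi)\ell^{-\kappa_1R}.
\]
\item There are a proper subgroup $\mathsf M\subset(G^\sharp)^P$ containing the diagonal $\SL_2(\Q_\ell)$ and a periodic orbit $x\mathsf M$ of volume at most $\ell^R$, such that $\mathrm{dist}(x,x_0)\leq T^{A_1}\ell^{-2T+A_1R}$.
\end{enumerate}
\end{thm}

\begin{prop}\label{equi}
Given $P$ and $0<\eta<1$, there are $\delta>0$ and $B$ such that the following holds for all large $\nu\in\nu_0\Z$. Let $\theta_1,\dots,\theta_P\in[0,1]$, and let $k_1,\dots,k_P\in\SL_2(\Z_\ell)$ have lower left entries divisible by $\ell^s$. Then one of the following holds.
\begin{enumerate}
\item For all smooth functions $\Phi_j$ on $X$,
\[
\Big|\E_{b\in\Z_\ell}\prod_j\Phi_j\Big(\nn\Big(\frac{k_jb+\theta_j}{\ell^\nu}\Big)\ba(\ell^{-\nu})\Big)-\prod_j\int_X\Phi_j\Big|\ll\ell^{-\delta\nu}\prod_j\|\Phi_j\|_B.
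\]
\item There are $j\neq j'$, a unit $\lambda\in\Z_\ell^\times$ and an integer matrix $A$ with entries of size at most $\ell^{\eta\nu}$, such that $k_jk_{j'}^{-1}\equiv\lambda A\bmod\ell^{\lceil(1-\eta)\nu\rceil}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tilde k_j$ be the conjugate of $k_j$ by $\mathrm{diag}(1,-1)$. Apply Theorem \ref{LMY} to $x_0=(\nn(\theta_j),\tilde k_j)_j$, which lies in a fixed compact set. Take $T=\nu/2$ and $R=\eta'\nu$, with $\eta'$ small in terms of $\eta$ and $A_1$.

In the second case of the theorem, $x$ has a bounded representative whose $\ell$-components are congruent to the $\tilde k_j$ modulo $\ell^{\lceil(1-\eta)\nu\rceil}$. Lemma \ref{periodic} then gives (2).

Suppose that the first case holds. Drop the index $j$ and let $(k_{21},k_{22})$ be the bottom row of $k$. With $z=k_{21}b+k_{22}$ we have
\[
\tilde k\nn(-b)=\nn(-kb)\MX{1/z}0{-k_{21}}z.
\]
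Choose an integer $b'\equiv kb\bmod\ell^\nu$, and multiply $(\nn(\theta),\tilde k\nn(-b)D_T^{-1})$ on the left by $D_T\nn(b')\in\Gamma^\sharp$. The real component becomes $\nn((b'+\theta)/\ell^\nu)\ba(\ell^{-\nu})$. The $\ell$-component lands in $K_s\,\mathrm{diag}(k_{22}^{-1},k_{22})$. So the average in (1) is the integral in Theorem \ref{LMY}, where $\varphi$ is a product of translates of the $\Phi_j$ by elements normalising $K_s$.

To make $\varphi$ compactly supported, multiply it by a product of smooth cutoffs at height $W$ in the cusps. The Sobolev norm is then $\ll W^{O(1)}\prod\|\Phi_j\|_B$ for a fixed $B$. Applied to the product of the cutoffs, the theorem shows that the discarded mass is $\ll W^{-1}+W^{O(1)}\ell^{-\kappa_1R}$. Taking for $W$ a small power of $\ell^R$ gives (1).
\end{proof}

\subsection{A differencing scheme}
Let $0<\eps<1$, $m=\lceil\eps n\rceil$ and $L=\lceil1/\eps\rceil$. Let $\mathcal A=(\Z/q)[r_1,r_2,\dots]$ and let $\cK_l\subset\SL_2(\mathcal A)$ be the kernel of reduction modulo $\ell^{lm}$. Then $[\cK_1,\cK_l]\subset\cK_{l+1}$ and $\cK_L=1$. If $(v-1)^2=0$, we call $v$ unipotent and write $v^r=1+r(v-1)$ for $r\in\mathcal A$.

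Let $\cW_0\subset\cK_1$ be a set of at most $J$ unipotent matrices with entries in $\Z/q$. The $j$-th \emph{step} consists in choosing $v_j\in\cW_{j-1}$ and putting
\[
\cW_j=\{w,\ v_j^{-r_j}wv_j^{r_j}\ :\ w\in\cW_{j-1},\ w\neq v_j\}.
\]

\begin{lm}\label{PET}
The $v_j$ can be chosen so that $\cW_S=\emptyset$, with $S$ bounded in terms of $J$ and $L$.
\end{lm}

\begin{proof}
We prove the following by descending induction on $l$. Given a coset $\mathcal C$ of $\cK_l$ in $\cK_1$, one can reach a set disjoint from $\mathcal C$ by steps with all $v_j\in\mathcal C$. The number of steps is bounded in terms of $L$ and the size of the current set. For $l=L$, at most one step is needed.

Let $l<L$ and consider a step with $v\in\mathcal C$. Conjugation by $v^r$ fixes $v$ and acts trivially on $\cK_l/\cK_{l+1}$. So it preserves every coset of $\cK_{l+1}$ in $\mathcal C$, as well as the complement of $\mathcal C$. Hence a coset of $\cK_{l+1}$ in $\mathcal C$ which does not meet the set before the step does not meet it afterwards. By induction we can empty the occupied cosets one after another. Each step at most doubles the size of the set, so the number of steps is bounded. The case $l=1$ is the lemma.
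\end{proof}

For $I\subset\{1,\dots,S\}$ put $\gamma_I=\prod_{j\in I}v_j^{r_j}$, in increasing order of $j$. Each $v_j$ is a conjugate of an element of $\cW_0$ by a word in the earlier $v_{j'}^{r_{j'}}$. By induction we obtain two facts.
\begin{itemize}
\item[(D1)] The entries of $\gamma_I-1$ are polynomials without constant term in $\ell^mr_1,\dots,\ell^mr_S$. So for $u\in\Z/q$, the element $\gamma_Iu\in\mathcal A$ has degree less than $L$.
\item[(D2)] On setting all variables except $r_j$ equal to zero, $\gamma_I$ becomes $1$ if $j\notin I$, and becomes $w^{r_j}$ for some $w\in\cW_0$ if $j\in I$.
\end{itemize}

\subsection{Orthogonality}
Fix a coset $U\subset\Z_\ell^\times$ of $\ell^s\Z_\ell$ and an integer $d\geq1$. Fix a finite set $\mathcal T\subset\Z_\ell$ of irrational algebraic numbers of degree at most $d$. Let
\[
c=\frac1{10d},\qquad0<\eps\leq\frac c6,\qquad m=\lceil\eps n\rceil,
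\]
with $n$ large. We call a matrix \emph{admissible} if it is of one of the forms
\[
\nn(\ell^m\theta)\quad(\theta\in\mathcal T),\qquad\nn(-\tau)\bar\nn(\ell^m\beta)\nn(\tau)\quad(\beta\in\Z_\ell^\times,\ \tau\in\ell^s\Z_\ell).
\]
We call a function $g$ on $U/q\Z_\ell$ \emph{slow} if $|g|\leq1$ and there is an admissible $w$ such that $|g(wu)-g(u)|\leq\ell^{-m}$ for all $u$. Slowness is preserved by complex conjugation and by translation by $\ell^s\Z_\ell$.

\begin{prop}\label{orth}
Given $J$, there are $\delta>0$ and $B$ with the following property. Let $g_1,\dots,g_J$ be slow, and let $\nu\in\nu_0\Z$ satisfy $(1-c)n\leq\nu\leq n-s$. Then for smooth $\Phi$ on $X$,
\[
\E_{u\in U}\Big(\Phi\big(\nn(u/q)\ba(\ell^{-\nu})\big)-\int_X\Phi\Big)\prod_jg_j(u)\ll q^{-\delta}\|\Phi\|_B.
\]
The constants depend only on $\Gamma,\ell,\mathcal T,d,\eps$ and $J$.
\end{prop}

\begin{proof}
We may assume $\int\Phi=0$ and $\|\Phi\|_B\leq1$, with $B$ chosen below. Write $\Phi(u)$ for $\Phi(\nn(u/q)\ba(\ell^{-\nu}))$. Let $\cW_0$ consist of the admissible matrices attached to the $g_j$, reduced modulo $q$, and apply Lemma \ref{PET}. Let $0<\eta\leq\eps/2$ be small in terms of $c,J,L$, and put $R=\lfloor q^\eta\rfloor$. We substitute for the $r_j$ independent random integers, each distributed as $r'-r$ with $r,r'$ independent and uniform in $\{1,\dots,R\}$.

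\smallskip\noindent\underline{Differencing}.
Let $v\equiv1\bmod\ell^m$ be unipotent. Let $F,g$ be functions on $U/q\Z_\ell$ bounded by $1$, with $g(vu)-g(u)\ll\ell^{-m}$. Since $v$ permutes $U/q\Z_\ell$,
\[
\E_ug(u)F(u)=\E_u\,g(u)\,\E_{r\leq R}F(v^ru)+O(R\ell^{-m}).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\E_ug(u)F(u)|^2\leq\E_{r,r'\leq R}\big|\E_uF(u)\overline{F(v^{r'-r}u)}\big|+O(R\ell^{-m}).
\end{equation}
If a factor of $F$ is almost invariant under $w$ in this sense, then its composite with $v^r$ is almost invariant under $v^{-r}wv^r$. We apply \eqref{CS} with $v=v_1,\dots,v_S$ in turn, taking for $g$ the product of all factors attached to $v$. After $j$ steps, each factor other than the translates of $\Phi$ is attached to an element of $\cW_j$. As $\cW_S=\emptyset$, we get
\begin{equation}\label{cube}
\Big|\E_u\Phi(u)\prod_jg_j(u)\Big|^{2^S}\ll\E_{\mathbf r}\Big|\E_u\prod_I\Phi_I(\gamma_I(\mathbf r)u)\Big|+R\ell^{-m},
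\end{equation}
where each $\Phi_I$ is $\Phi$ or $\overline\Phi$.

\smallskip\noindent\underline{Generic position}.
Call $x\in\Z/q$ \emph{$(Q_0,Z_0)$-small} if $Qx\equiv z\bmod q$ for some integers $0<Q\leq Q_0$ and $|z|\leq Z_0$. Call $(\mathbf r,u)$ \emph{exceptional} if $\gamma_I(\mathbf r)u-\gamma_{I'}(\mathbf r)u$ is $(q^{2\eta},2q^{c+2\eta})$-small for some $I\neq I'$. We claim that this has probability $O(1/R)$.

For admissible $w$, let $X_w(u)$ be the coefficient of $r$ in $w^ru$. It equals $\ell^m\theta$ or $-\ell^m\beta(u+\tau)^2$. In the first case it is not $(q^c,q^{2c})$-small. Indeed, $Q\ell^m\theta-z$ is a non-zero algebraic number with bounded denominator and with conjugates $O(q^{2c})$, so its $\ell$-adic absolute value is $\gg q^{-2cd}=q^{-1/5}$. In the second case, each of the $O(q^{3c})$ pairs $(Q,z)$ determines the square of the unit $u+\tau$ modulo a power of $\ell$ which is at least $q^{1-2c}$. So $X_w(u)$ is $(q^c,q^{2c})$-small for a proportion $O(q^{5c-1})=O(q^{-1/2})$ of $u$. We discard these $u$, for all $w\in\cW_0$.

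Fix one of the remaining $u$, and $I\neq I'$. By (D1), $F=\gamma_Iu-\gamma_{I'}u$ is a polynomial of degree at most $L$. By (D2), one of its coefficients is $\pm X_w(u)$ with $w\in\cW_0$. Let $\mathcal B$ be the set of integer points $\mathbf r\in(-R,R)^S$ at which $F$ is $(q^{2\eta},2q^{c+2\eta})$-small.

Suppose that no non-zero rational polynomial of degree at most $L$ vanishes on $\mathcal B$. Put $K=\binom{S+L}L$. Then there are $K$ points of $\mathcal B$ at which the matrix of the monomials of degree at most $L$ is non-singular. Its minors are integers of size $O(R^{LK})$. Apply Cramer's rule in $\Z/q$, and multiply by the $K$ integers $Q$ attached to these points. This shows that every coefficient of $F$ is $(Q_1,Q_1q^{c+2\eta})$-small, with $Q_1\ll q^{(L+2)K\eta}$. For small $\eta$, this contradicts the choice of $u$.

So $\mathcal B$ lies in a hypersurface of degree at most $L$. Each $r_j$ takes any given value with probability at most $1/R$. By the Schwartz--Zippel lemma, $\mathcal B$ has probability at most $L/R$. This proves the claim.

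\smallskip\noindent\underline{Equidistribution}.
Fix $\mathbf r$, and lift the $\gamma_I(\mathbf r)$ to $\SL_2(\Z_\ell)$. Consider a coset $u'+\ell^{n-\nu}\Z_\ell\subset U$. Let $0\leq u_I<\ell^{n-\nu}$ be the residue of $\gamma_Iu'$, and put
\[
k_I=\MX{\ell^{n-\nu}}{u_I}01^{-1}\gamma_I\MX{\ell^{n-\nu}}{u'}01,\qquad\theta_I=u_I/\ell^{n-\nu}.
\]
Then $k_I\in\SL_2(\Z_\ell)$ and $k_I\equiv\MX1*01\bmod\ell^m$. For $u=u'+\ell^{n-\nu}b$ we have
\[
\gamma_Iu=u_I+\ell^{n-\nu}k_Ib,\qquad\gamma_Iu/q=(k_Ib+\theta_I)/\ell^\nu.
\]
Apply Proposition \ref{equi} with $P=2^S$ and the present $\eta$. As $S$ is bounded, this fixes $B$. In case (1), the mean of $\prod_I\Phi_I(\gamma_Iu)$ over the coset is $O(q^{-\delta'})$ for some $\delta'>0$, because $\int\Phi=0$.

In case (2), we have $k_Ik_{I'}^{-1}\equiv\lambda A\bmod\ell^{\nu'}$, with $\nu'=\lceil(1-\eta)\nu\rceil\geq m$. The integers $A_{21}$ and $A_{11}-A_{22}$ are divisible by $\ell^m$ and have size at most $2q^\eta<\ell^m$, so they vanish. We may take $A_{11}>0$. Then $A_{11}(k_Ib-k_{I'}b)\equiv A_{12}\bmod\ell^{\nu'}$ for all $b$. With $Q=A_{11}\ell^{\nu-\nu'}\leq q^{2\eta}$, it follows that
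\[
Q(\gamma_Iu-\gamma_{I'}u)\equiv Q(u_I-u_{I'})+A_{12}\ell^{n-\nu'}\bmod q.
\]
The right side has size at most $2q^{c+2\eta}$. So $(\mathbf r,u)$ is exceptional for every $u$ in the coset.

The right side of \eqref{cube} is therefore $O(q^{-\delta'}+R^{-1}+R\ell^{-m})$, as required.
\end{proof}

\section{Non-triviality of modular symbols and L-values}

We prove Theorem C in \S4.1 and deduce Theorem A in \S4.2.

\subsection{Non-triviality, I}
Let $\Gamma$ and $\cH$ be as in \S2, and let $U$ and $\alpha_1,\dots,\alpha_h$ be as in Theorem C.

\begin{thm}\label{main}
For every sufficiently small $t_0>0$ there is an $n_0$ with the following property. If $\omega_1,\dots,\omega_h\in\cH$ satisfy $t_0/2\leq\max\|\omega_j\|\leq t_0$ and $n\geq n_0$, then
\[
\Theta(u)=\sum_{j=1}^h\int_{\alpha_ju/q}^{i\infty}\omega_j
\]
is not constant modulo $\Z$ on $U$.
\end{thm}

\begin{proof}
Choose positive integers $d_j$ prime to $\ell$ such that $\alpha_j/d_j$ is a square in $\Z_\ell$. Replace $\alpha_j$ by $\alpha_j/d_j$, the form $\omega_j$ by its pullback under $z\mapsto d_jz$, and $M$ by $M\prod d_j$. This changes neither $\Theta$ nor the norms. There are finitely many possibilities for the index of the largest form. After renumbering and rescaling $u$, we may thus assume that
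\[
t:=\|\omega_1\|=\max\|\omega_j\|,\qquad\alpha_1=1,\qquad\alpha_j\in(\Z_\ell^\times)^2.
\]
Let $d=[\Q(\alpha_1,\dots,\alpha_h):\Q]$ and $\mathcal T=\{1/\alpha_j:j\geq2\}$. Let $c,\eps,m$ be as in \S3.3, with $\eps$ to be chosen. We assume that $t\leq t_1$, $c_1t^2\leq\frac14$ and $16\pi^2t^2\leq\frac18$, with $t_1,c_1$ as in Lemma \ref{spec}. Write $\sigma_j=\sigma_{\omega_j}$.

\smallskip\noindent\underline{The cut}.
Let $\nu_1$ be the largest multiple of $\nu_0$ not exceeding $n-3m$. Put $Y=\ell^{-\nu_1}$, $Y'=1/(M_0q^2Y)$ and $\beta_j=-1/(M_0\alpha_j)$. By Lemma \ref{reflect},
\[
\ee(\Theta(u))=F_{\rm mid}(u)F_{\rm out}(u),\qquad F_{\rm out}=\prod_jg_j^+g_j^-,
\]
where
\begin{gather*}
F_{\rm mid}(u)=\prod_j\sigma_j(\alpha_ju/q+iY')\,\overline{\sigma_j(\alpha_ju/q+iY)},\\
g_j^+(u)=\sigma_j(\alpha_ju/q+iY),\qquad g_j^-(u)=\ee\Big(-\int_{\beta_ju^{-1}/q+iY}^{i\infty}\omega_j'\Big).
\end{gather*}
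The matrix $\nn(\ell^m/\alpha_j)$ adds $\ell^m$ to $\alpha_ju$, and $\bar\nn(\ell^m/\beta_j)$ adds $\ell^m$ to $\beta_j/u$. Inequality \eqref{lip} also holds for $\omega_j'$, and $qY\geq\ell^{3m}$. Hence all the factors $g_j^\pm$ other than $g_1^+$ are slow. Let $g^*$ be their product.

Suppose that $\Theta$ is constant modulo $\Z$. Then
\begin{equation}\label{equal}
|\E_uF_{\rm mid}(u)|=|\E_uF_{\rm out}(u)|.
\end{equation}

\smallskip\noindent\underline{The middle part}.
Let $\nu$ be the largest multiple of $\nu_0$ not exceeding $n-s$. Then $F_{\rm mid}(u)=\prod_j\Phi_j(\nn(\alpha_ju/q)\ba(\ell^{-\nu}))$, where
\[
\Phi_j(g)=\sigma_j(g\ba(\ell^\nu Y'))\,\overline{\sigma_j(g\ba(\ell^\nu Y))}.
\]
This is a function on $X$, and $\|\Phi_j\|_B\ll_Bq^{3\eps B}$. Its integral is $C_{\omega_j}(T)$, with $T=\log(Y/Y')=6\eps\log q+O(1)$. By Lemma \ref{spec}, the integral is $\gg q^{-96\pi^2\eps t^2}$ for large $n$.

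Split $U$ into cosets of $\ell^{n-\nu}\Z_\ell$. For $u=u'+\ell^{n-\nu}b$ we have $\alpha_ju/q=(k_jb+\theta_j)/\ell^\nu$, with $\theta_j\in[0,1]$ and $k_jb=\alpha_jb+b_j$ for some $b_j\in\Z_\ell$. As $\alpha_j$ is a square, $k_j$ is given by an upper triangular element of $\SL_2(\Z_\ell)$. Apply Proposition \ref{equi} with $P=h$ and $\eta=c$. Case (2) would give
\[
A_{11}\equiv(\alpha_j/\alpha_{j'})A_{22}\bmod\ell^{\lceil(1-c)\nu\rceil},\qquad A_{22}\neq0.
\]
This is impossible for large $\nu$, since the difference of the two sides is non-zero and has $\ell$-adic absolute value $\gg\ell^{-cd\nu}$. So case (1) holds. We obtain $\delta_0>0$ and $B_0$, independent of $\eps$ and $t$, such that
\begin{equation}\label{lower}
q^{-96\pi^2h\eps t^2}\ll|\E_uF_{\rm mid}(u)|+q^{-\delta_0+3hB_0\eps}.
\end{equation}

\smallskip\noindent\underline{The outer part}.
We decompose $g_1^+$ according to scale. Fix a smooth compactly supported $\kappa\geq0$ on $\R$ with integral $1$, and put
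\[
G_y(x)=\int\kappa(v)\sigma_1(x+vy+iY)\,dv.
\]
Thus $g_1^+(u)=G_0(u/q)$. Let $Y=y_0<y_1<\dots<y_k$ be the numbers $\ell^{-\nu}$ with $\nu\in\nu_0\Z$ and $(1-c)n\leq\nu\leq\nu_1$. Then $k\leq n$ and
\begin{equation}\label{LP}
G_0=(G_0-G_{y_0})+\sum_{l<k}(G_{y_l}-G_{y_{l+1}})+G_{y_k}.
\end{equation}
Each term has the form $x\mapsto\rho(\nn(x)\ba(y))$, where $y$ is one of the $y_l$ and
\[
\rho(g)=\int\sigma_1(g\nn(v)\ba(\lambda))\,d\mu(v),\qquad\lambda=Y/y\leq1.
\]
In the first term, $\lambda=1$ and $\mu$ is the unit mass at $0$ minus $\kappa(v)dv$. In the middle terms, $\mu$ has density $\kappa(v)-\ell^{-\nu_0}\kappa(\ell^{-\nu_0}v)$. In the last term, it has density $\kappa$.

In all cases $\|\rho\|_B\ll_B1$. This is clear for the first term. For the others, let $\mathsf N,\bar{\mathsf N},\mathsf A$ be the generators of $\nn(x),\bar\nn(x),\ba(e^x)$. Moving a derivative past $\nn(v)$ turns it into a combination of these three, with coefficients polynomial in $v$. The operator $\mathsf N$ acts as $d/dv$ and is removed by integration by parts. The other two move past $\ba(\lambda)$ with factors $\lambda$ and $1$. The result is a sum of integrals of the same type, with $\sigma_1$ replaced by its derivatives, so the argument iterates.

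Consider a term other than the last, so that $\mu$ has total mass zero. Then $\rho=\mathsf N\rho_1$, where $\rho_1$ is defined like $\rho$ with the compactly supported density $-\mu((-\infty,v])$. As before, $\|\rho_1\|_1\ll1$. From $\Ad(\nn(r))\mathsf A=\mathsf A-r\mathsf N$ we get
\[
r\,\pi(\nn(r))\rho=\mathsf A\pi(\nn(r))\rho_1-\pi(\nn(r))\mathsf A\rho_1.
\]
Since $\mathsf A$ is skew-adjoint, it follows that
\begin{equation}\label{decay}
\langle\pi(\nn(r))\rho,\rho\rangle\ll(1+|r|)^{-1}.
\end{equation}
Put $x_u=\nn(u/q)\ba(y)$. Translating $u$ by $rqy\in\ell^s\Z$ replaces $x_u$ by $x_u\nn(r)$. Averaging over $1\leq r\leq R$ and applying Cauchy--Schwarz gives
\[
|\E_u\rho(x_u)g^*(u)|^2\leq\E_{r,r'\leq R}\big|\E_u\Phi_{r,r'}(x_u)\,g^*(u+rqy)\overline{g^*(u+r'qy)}\big|,
\]
where $\Phi_{r,r'}(g)=\rho(g\nn(r))\overline{\rho(g\nn(r'))}$. The character $\psi$ has cancelled, so $\Phi_{r,r'}$ is a function on $X$. It satisfies $\|\Phi_{r,r'}\|_B\ll R^{2B}$. By Proposition \ref{orth} with $J=4h-2$, and by \eqref{decay}, the right side is
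\[
\ll R^{-1}\log(2R)+q^{-\delta}R^{2B}.
\]
Taking for $R$ a small power of $q$, we see that such a term contributes a fixed negative power of $q$ to $\E_uF_{\rm out}$. The exponent depends on $\eps$ but not on $t$.

For the last term we have $\lambda\ll q^{3\eps-c}\leq q^{-c/2}$. The distance $T$ from $i$ to $i+r$ satisfies $e^T\geq r^2$. So Lemma \ref{spec} gives
\[
\int_X|\rho|^2=\iint\kappa(v)\kappa(v')\Big\langle\pi\Big(\nn\Big(\frac{v-v'}\lambda\Big)\Big)\sigma_1,\sigma_1\Big\rangle\,dv\,dv'\ll\lambda^{2c_1t^2}.
\]
By Proposition \ref{orth} with all $g_j=1$, the mean of $|\rho(x_u)|^2$ differs from this integral by $O(q^{-\delta})$. Summing over \eqref{LP}, we conclude that
\begin{equation}\label{upper}
|\E_uF_{\rm out}(u)|\ll q^{-cc_1t^2/2}+q^{-\delta_1},
\end{equation}
where $\delta_1>0$ depends on $\eps$ but not on $t$.

\smallskip\noindent\underline{Conclusion}.
Choose $\eps\leq c/6$ such that $96\pi^2h\eps\leq cc_1/4$ and $3hB_0\eps\leq\delta_0/2$. This fixes $\delta_1$. Let $t_0$ be so small that $cc_1t_0^2\leq\min(\delta_0,\delta_1)$. Then \eqref{equal}, \eqref{lower} and \eqref{upper} give
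\[
q^{-cc_1t^2/4}\ll q^{-cc_1t^2/2}.
\]
As $t\geq t_0/2$, this fails once $n$ is large in terms of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The homology of a finite cover of $X_1(M)$ maps onto a subgroup of finite index in $H$. So we may assume $M\geq4$ and $\ord_\ell M=s$. Let $\Lambda_n\subset\cH^h$ be the group of tuples having integral periods on $H_n$. It contains the lattice $\Lambda$ dual to $H^h$, and $\Lambda_n/\Lambda$ is the Pontryagin dual of $H^h/H_n$.

The period of a tuple on $\mathbf c_n(u)$ is $\Theta(u_0)-\Theta(u)$. By Theorem \ref{main}, for $n\geq n_0$ the group $\Lambda_n$ has no element of norm in $[t_0/2,t_0]$. Taking multiples, it has no non-zero element of norm at most $t_0$. So the balls of radius $t_0/2$ about its points are disjoint. Comparing volumes bounds $[\Lambda_n:\Lambda]$ independently of $n$.
\end{proof}

\subsection{Non-triviality, II}
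We first prove a bound which is uniform in $p$.

\begin{prop}\label{content}
For every $r\geq1$ there are positive integers $\Delta_r$ and $n_r$ such that
\[
\min_{k\equiv1\bmod\ell^r}v_p(\cL(\chi^k))\leq v_p(\Delta_r)
\]
for all $n\geq n_r$, all $\chi\in\fX_n$, all $p\neq\ell$ and all $\iota_p$.
\end{prop}

\begin{proof}
Let $\alpha_1=1,\dots,\alpha_h$ represent the roots of unity of $\Z_\ell$ modulo $\pm1$. Their ratios are irrational. Let $n\geq2r$, and write $\chi(1+\ell^{n-r})=\ee(-u_0/\ell^r)$ with $\ell\nmid u_0$. For $u\in\Z_\ell^\times$, put
\[
T(u)=\ell^{r+1-n}\sum_{\substack{k\bmod\ell^{n-1}\\k\equiv1\bmod\ell^r}}\chi^{-k}(u)\cL(\chi^k).
\]
Insert \eqref{birch}. Only those $a$ with $\chi(a/u)^{\ell^r}=1$ survive. Up to sign, they are $a=\alpha_ju+b\ell^{n-r}$ with $b\bmod\ell^r$. For $u\equiv u_0\bmod\ell^r$ we find
\[
T(u)=\sum_j\phi_j(\alpha_ju/q),\qquad\phi_j(x)=\sum_{b\bmod\ell^r}\ee\Big(-\frac b{\alpha_j\ell^r}\Big)\phi\Big(x+\frac b{\ell^r}\Big).
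\]
The functions $\phi_j$ do not depend on $n$ or $\chi$, and their values are algebraic integers.

Put $M=N\ell^{2r}$. Each $\phi_j(x)$ is the integral from $i\infty$ to $x$ of a complex harmonic form on $X_1(M)$. For $j=1$, the holomorphic part of this form is a non-zero multiple of
\[
\sum_{k\equiv1\bmod\ell^r}a_k(f)\ee(kz)\,dz,
\]
which is non-zero since $a_1(f)=1$. So the sum of the periods of these forms is a non-zero homomorphism $\mathrm{per}:H^h\to\overline\Z$. Fix a non-zero rational integer $\Delta$ divisible by one of its values.

Take $s=\ord_\ell M$ in Theorem C. Only finitely many cosets $U$ occur, so $[H^h:H_n]\leq C$ for $n\geq n_r$, uniformly in $\chi$. We have $\mathrm{per}(\mathbf c_n(u))=T(u)-T(u_0)$. Let $v$ be the minimum in the statement. As $p\neq\ell$, every $T(u)$ has valuation at least $v$. The same then holds for every element of $\mathrm{per}(H_n)\supset C!\,\mathrm{per}(H^h)$. Hence we may take $\Delta_r=C!\,|\Delta|$.
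\end{proof}

\begin{proof}[Proof of Theorem A]
Let $p\neq\ell$. Let $p^j$ be the order of the residue field of $E_f(\mu_\ell)$ at $\iota_p$, and put $r=\ord_\ell(p^j-1)\geq1$. The Frobenius of this completion acts on $\mu_{\ell^\infty}$ through a topological generator of $1+\ell^r\Z_\ell$. By \eqref{birch},
\begin{equation}\label{gal}
v_p(\cL(\chi^k))=v_p(\cL(\chi))\qquad(k\equiv1\bmod\ell^r).
\end{equation}
So Proposition \ref{content} gives $v_p(\cL(\chi))\leq v_p(\Delta_r)$ for all $\chi\in\fX_n$ with $n\geq n_r$. This is (1).

As $j\leq[E_f(\mu_\ell):\Q]$, we have $r\leq\ord_\ell(p^{\ell-1}-1)+O(1)$. Fix $r'\geq1$ and consider the primes with $\ord_\ell(p^{\ell-1}-1)\leq r'$. They have density $1-\ell^{-r'}$. Only finitely many integers $\Delta_r$ occur for them, so all but finitely many of them satisfy the conclusion of (2), for every $\iota_p$. Letting $r'\to\infty$ proves (2).

Finally, let $p\nmid\ell\Delta_1$ and $n\geq n_1$. By Proposition \ref{content}, $\cL(\chi)$ is a unit for some $\chi\in\fX_n$. By \eqref{gal}, it is a unit for a proportion at least $\ell^{-r}$ of $\fX_n$. This is (3).
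\end{proof}

\section{Selmer groups}

In this section we deduce Corollary B. Let $f$ be the newform of $E$ and $\Omega_E$ its real period. We write $\Sel$ for the $p^\infty$-Selmer group of $E$. Let $p\nmid6N\ell$ lie in the set given by Theorem A(2). After removing finitely many primes, we may assume that the Galois group surjects onto $\mathrm{GL}(T_pE)$ (\cite{Se}), that $\Omega/\Omega_E$ is a $p$-adic unit, and that Kato's Euler system, normalised by $\Omega_E$, is integral at $p$.

\begin{proof}[Proof of Corollary B]
The degree of $\Q_n$ is prime to $p$. So after extending scalars to $\mathcal O=\Z_p[\mu_{\ell^n}]$, the group $\Sel(\Q_n)$ is the direct sum of $\Sel(\Q_{n-1})$ and of its $\chi$-parts for $\chi\in\fX_n$. We show that these parts vanish for large $n$.

For a fixed prime $v\neq\ell$, the order of $\chi(v)$ modulo $p$ tends to infinity with $n$. Hence for large $n$ the Euler polynomials of $L(E,\chi^{\pm1},s)$, evaluated at $s=1$, are units at the primes dividing $N$ and have valuation $-1$ at $p$. For the same reason, the $\chi^{\pm1}$-parts of the $p$-primary groups of points of $E$ over the residue fields above $p$ vanish. The logarithm then identifies the $\chi^{\pm1}$-parts of the local points with $p\mathcal O$. By duality, the dual exponential identifies the singular quotient $H^1_s(\Q_p,T)$ with $p^{-1}\mathcal O$, where $T=T_pE\otimes\chi^{\pm1}$.

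By Kato's reciprocity law (\cite[Thms.~6.6 and 9.7]{Ka}), the dual exponential of the bottom class of his Euler system for $T$ is, up to a unit, the twisted value $L(1)/\Omega_E$ with the Euler factors at $Np$ removed. Gauss sums of conductor $\ell^n$ are units at $p$. By Theorem A(2), this value therefore has valuation $-1$, and the class generates $H^1_s(\Q_p,T)$. Now \cite[Thm.~2.2.10]{Ru} shows that the corresponding part of the Selmer group is zero. The hypotheses of that theorem hold, and its error terms vanish, because the absolute Galois group of $\Q^{\rm ab}$ surjects onto $\SL(T_pE)$. Thus $\Sel(\Q_n)=\Sel(\Q_\infty)$ for large $n$. In particular, $\Sel(\Q_\infty)$ is cofinitely generated over $\Z_p$.

Let $F$ be as in (2). Put $F_\infty=F\Q_\infty$ and $\mathcal G=\mathrm{Gal}(F_\infty/\Q_\infty)$. We have $E(F_\infty)[p]=0$. So the cokernel of $\Sel(\Q_\infty)\to\Sel(F_\infty)^{\mathcal G}$ embeds in the sum of the groups $H^1(\mathcal G_w,E(F_{\infty,w}))$. These vanish at the infinite places and at the unramified places of good reduction, which include those above $p$. There are finitely many other places. At each of them the group equals $H^1(\mathcal G_w,E(F_{\infty,w})[p^\infty])$, which is finite.

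As $\mathcal G$ is a $p$-group, Nakayama's lemma shows that $\Sel(F_\infty)$ is cofinitely generated. It contains every $\Sel(F\Q_n)$, so the rank of $E(F\Q_n)$ is constant for $n\geq n'$, say. The torsion of $E(F_\infty)$ has finite order $k$ by \cite{Ri}. For $x\in E(F_\infty)$ and $\gamma\in\mathrm{Gal}(F_\infty/F\Q_{n'})$, the point $\gamma x-x$ is torsion. Hence $kE(F_\infty)\subset E(F\Q_{n'})$, which proves (2). The case $F=\Q$ shows that $E(\Q_n)$ stabilises along with the Selmer group. So the Tate--Shafarevich group does too, which completes (1).
\end{proof}

\appendix
\section{Periodic orbits}

We prove the lemma used in Proposition \ref{equi}. It is a simple case of the comparison between volume and discriminant (cf.\ \cite{EMV}). The notation is that of \S3.1. Volumes are induced by the metric, so for $x$ in a compact set, a fixed neighbourhood of $x$ in a periodic orbit has volume $\gg1$.

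\begin{lm}\label{periodic}
Let $x=(x_j)\in(G^\sharp)^P$, where $x_j=(g_j,k_j)$ with $g_j$ in a fixed compact set and $k_j\in\SL_2(\Z_\ell)$. Let $\mathsf M$ be a proper closed subgroup of $(G^\sharp)^P$ containing the diagonal $\SL_2(\Q_\ell)$. Suppose that $x\mathsf M\subset(X^\sharp)^P$ is periodic, of volume $V$. Then there are $j\neq j'$, a unit $\lambda\in\Z_\ell^\times$ and an integer matrix $A$ such that $k_jk_{j'}^{-1}=\lambda A$ and $\|A\|^2\ll V$.
\end{lm}

\begin{proof}
The Lie algebra of $\mathsf M\cap\SL_2(\Q_\ell)^P$ contains the diagonal $\mathfrak{sl}_2$. It is therefore $\mathfrak{sl}_2\otimes\mathcal R$ for a unital subalgebra $\mathcal R\subset\Q_\ell^P$, and such a subalgebra is defined by equalities of coordinates. If $\mathcal R=\Q_\ell^P$, then $\mathsf M\cap\SL_2(\Q_\ell)^P$ is open and normalised by the diagonal, so it is all of $\SL_2(\Q_\ell)^P$. By strong approximation the orbit is then the whole space. So $\mathsf M$ is open, and hence not proper.

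We may thus assume that the first two coordinates agree on $\mathcal R$. Since $\mathsf M$ normalises $\mathfrak{sl}_2\otimes\mathcal R$, every $\mathsf m\in\mathsf M$ satisfies $\mathsf m_{1,\ell}=\pm\mathsf m_{2,\ell}$. Put $k=k_1k_2^{-1}$. If $\mathsf m$ stabilises the point $x$, then the elements $\gamma_j=x_j\mathsf m_jx_j^{-1}\in\Gamma^\sharp$ satisfy
\begin{equation}\label{tie}
\gamma_1=\pm k\gamma_2k^{-1}.
\end{equation}
Let $\Gamma'$ be the group of $\gamma\in\Gamma^\sharp$ with $k\gamma k^{-1}\in\SL_2(\Z[1/\ell])$. By \eqref{tie}, there is a well defined $\SL_2(\Q_\ell)$-equivariant map
\[
z:x\mathsf M\to\Gamma'\backslash G^\sharp,\qquad x\mathsf m\mapsto\Gamma'x_2\mathsf m_2.
\]
So $\Gamma'\backslash G^\sharp$ carries an $\SL_2(\Q_\ell)$-invariant probability measure. In particular $\Gamma'$ is infinite.

Let $\mathfrak l$ be the Lie algebra of the Zariski closure of $\Gamma'$. The map $\Gamma'g\mapsto\Ad(g_\ell)^{-1}\mathfrak l$ gives an invariant probability measure on a Grassmannian of $\mathfrak{sl}_2(\Q_\ell)$. There is none on lines or on planes, so $\Gamma'$ is Zariski dense. Conjugation by $k$ therefore preserves $M_2(\Q)$, and $k=\lambda A$ for a primitive integer matrix $A$. Both $\lambda$ and $\det A$ are $\ell$-adic units. By elementary divisors, $\Gamma'$ has finite index $\gg|\det A|$ in $\Gamma^\sharp$. Its projection to $G$ is dense, so Haar measure is the only $\SL_2(\Q_\ell)$-invariant probability measure on $\Gamma'\backslash G^\sharp$.

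Again by \eqref{tie}, the element
\[
w(x\mathsf m)=(g_2\mathsf m_{2,\infty})^{-1}A^{-1}(g_1\mathsf m_{1,\infty})\in\mathrm{PGL}_2(\R)
\]
is well defined, and it is $\SL_2(\Q_\ell)$-invariant. Hence, conditionally on $w$, the point $z$ is Haar distributed.

Let $\mathsf m$ and $\mathsf m'$ lie in a fixed bounded neighbourhood of $1$ and give the same $w$. Then $g=g_2\mathsf m'_{2,\infty}\mathsf m_{2,\infty}^{-1}g_2^{-1}$ and $AgA^{-1}$ are both bounded. By the Cartan decomposition of $A$, the set of such $g\in G$ has Haar measure $\ll|\det A|/\|A\|^2$. So the corresponding neighbourhood of $x$ in $x\mathsf M$ has probability
\[
\ll[\Gamma^\sharp:\Gamma']^{-1}\,|\det A|\,\|A\|^{-2}\ll\|A\|^{-2}.
\]
It also has probability $\gg1/V$, and the lemma follows.
\end{proof}

\end{document}
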